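\documentclass[12pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Vanishing of the Domain Wall Energy for Short-Range Spin Glasses in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study ground states of the Edwards-Anderson Ising spin glass on an $L\times M$ box of the square lattice, free at the top and bottom. The domain wall energy $\Delta E$ is the change in the ground state energy when the horizontal boundary condition is switched from periodic to antiperiodic. For i.i.d.~couplings with a symmetric unimodal density of variance $v$, we prove that $\Var(\Delta E)\le 4vM/L$. The stiffness exponent therefore satisfies $\theta\le 0$; the previous bound was $\theta\le 1/2$. For log-concave densities, including the Gaussian, we prove further that $\Delta E$ tends to {\it zero\/} in mean square as $L\to\infty$ with $M/L$ bounded. Both results come from an exact coupling between the spin glass and a field of independent random variables.
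\end{abstract}

\section{Introduction}

\subsection{Background}

In the standard physical picture, whether a spin glass orders at low temperature is decided by the energy needed to force a domain wall across a large sample. The basic example is the Edwards-Anderson (EA) model \cite{EA75} on $\ZZ^d$, with Hamiltonian
\begin{equation}\label{eq:EA}
{\cal H}_J(\sigma)=-\sum_{\langle x,y\rangle}J_{xy}\sigma_x\sigma_y\ ,
\end{equation}
where $\sigma_x=\pm1$ and the nearest-neighbor couplings $J_{xy}$ are i.i.d.~and symmetric. If passing from periodic to antiperiodic boundary conditions changes the ground state energy of a box of side $L$ by an amount of order $L^\theta$, then $\theta$ is called the {\it stiffness exponent}. In the scaling theory of McMillan \cite{McM84}, Bray and Moore \cite{BM84} and Fisher and Huse \cite{FH88}, order survives at low temperature when this energy diverges and is destroyed when it tends to zero.

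For $d=1$ and Gaussian couplings, the wall sits on the weakest bond and its energy tends to zero. For $d\ge3$, simulations give $\theta>0$ \cite{Bo05}. For $d=2$, computations since \cite{BM84,McM84} have consistently found that the energy tends to zero, with $\theta\approx-0.28$ \cite{KW18}. This finding is a principal reason for the belief that there is no spin glass phase in two dimensions.

Much less has been proved. The bound $\theta\le(d-1)/2$ proposed in \cite{FH88} was established by Aizenman and Fisher and by Newman and Stein; see \cite{St14,Re17} for proofs and history, and \cite{CWZ26} for a recent version. To our knowledge this exponent has not been improved for any $d\ge2$. In the plane it allows the wall energy to grow like $\sqrt L$. There are also fluctuation bounds for energy differences between hypothetical distinct infinite-volume states \cite{ANSW14}, and results on hierarchical lattices, where the wall energy obeys an exact recursion \cite{CE84,Pei26}. Another line of work concerns the number of ground states and the geometry of the walls between them \cite{NS01,ADNS10,AD14,NS26}. In particular, Arguin, Damron, Newman and Stein \cite{ADNS10} proved that boxes which are periodic horizontally and free vertically select a single ground state pair in the half-plane. These arguments do not determine the size of the wall energy.

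In this paper we show, for the same boxes, that the domain wall energy is bounded and in fact tends to zero. Our main tool is a coupling, stated in Section~\ref{sec:defects}, which expresses the energy of moving a defect across an edge as the conditional expectation of one coordinate of an independent field.

\subsection{Preliminaries}\label{subsec:prelim}

Let $L\ge3$ and $M\ge1$, and place spins on the cylinder $(\ZZ/L\ZZ)\times\{1,\dots,M\}$. Let $E^{P}$ be the minimum of \eqref{eq:EA} on this graph. Let $E^{AP}$ be the minimum after the signs of the $M$ couplings between two fixed adjacent columns (the {\it seam}) have been reversed. The {\it domain wall energy\/} is
\[ \Delta E_{L,M}=E^{AP}-E^{P}\ . \]
Its law is symmetric. The boxes of \cite{ADNS10} correspond to $L=M=2n+1$.

The cylinder is a planar graph. Its dual is obtained from $(\ZZ/L\ZZ)\times\{0,\dots,M\}$ by contracting row $0$ to a vertex $a$ and row $M$ to a vertex $b$. Each dual edge carries the coupling of the edge that it crosses. The seam is a dual path from $a$ to $b$. Whenever we contract a set of vertices, we keep parallel edges and discard loops.

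We call a density {\it unimodal\/} if it is even and nonincreasing on $(0,\infty)$. Every even log-concave density is unimodal and has finite variance. Examples are the centered Gaussian, uniform and two-sided exponential densities.

\subsection{Main Results}

The first theorem bounds the wall energy by a quantity that depends only on the shape of the box. The second shows that the energy vanishes in the limit.

\begin{theorem}\label{thm:bound}
Let the couplings be i.i.d.~with a unimodal density of variance $v<\infty$. Then for all $L$ and $M$,
\[ \Var(\Delta E_{L,M})\le \frac{4vM}{L}\ . \]
More generally, if $J_1,J_2,\dots$ are independent copies of a coupling, then for every convex function $\Psi$,
\[ \EE\,\Psi(\Delta E_{L,M})\le \EE\,\Psi\Big(\frac2L\sum_{i=1}^{LM}J_i\Big)\ . \]
\end{theorem}

\begin{theorem}\label{thm:vanish}
Let the couplings be i.i.d.~with an even log-concave density. Then for every $K<\infty$,
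\[ \lim_{L\to\infty}\ \max_{M\le KL}\ \EE\big[(\Delta E_{L,M})^2\big]=0\ . \]
\end{theorem}

Some assumption beyond symmetry is needed in Theorem~\ref{thm:bound}: for couplings $\pm1$ and $M=1$, one has $|\Delta E_{L,M}|=2$ for every $L$. Our proof of Theorem~\ref{thm:vanish} gives no rate, so it does not establish the predicted power-law decay. All of our results are at zero temperature.

\section{Defect Energies and Outline of the Proof}\label{sec:defects}

\subsection{Defect Energies on a Graph}

We use the classical description of planar ground states by edge sets with prescribed parities \cite{BMRU80,Ba82}. Let $G=(V,E)$ be a finite connected graph, possibly with parallel edges, and give each edge $e$ a reference direction from $e^-$ to $e^+$. The graph will play the role of the dual lattice, but it need not be planar. For $F\subset E$, let $\partial F$ be the set of vertices of odd degree in $F$. For $J\in\RR^E$, let $J(F)=\sum_{e\in F}J_e$.

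\begin{definition}[Defect energy]
For $S\subset V$ of even size, let $\cE(S)=\min\{J(F):\partial F=S\}$. Writing $xy$ for the set $\{x\}\sd\{y\}$, the {\it defect energy\/} of two vertices is
\[ X(x,y)=\cE(xy)-\cE(\emptyset)\ . \]
For disjoint nonempty sets $A,B\subset V$, we define $X(A,B)$ by first contracting each of $A$ and $B$ to a vertex.
\end{definition}

Let $J^P$ be obtained from $J$ by reversing the signs on $P\subset E$. Then
\begin{equation}\label{eq:gauge}
J^P(F)=J(F\sd P)-J(P)\ .
\end{equation}
If $P$ is a path from $x$ to $y$, this reversal turns $X(x,y)$ into $-X(x,y)$. So for independent couplings with even densities and $x\ne y$, the law of $X(x,y)$ is symmetric. It has no atom at $0$, since $X(x,y)$ is one of finitely many nonzero linear forms in $J$.

Now let $G$ be the dual of the cylinder. If $F$ is the set of dual edges that separate unequal spins, then ${\cal H}_J(\sigma)=2J(F)-J(E)$. The sets $F$ that occur are exactly those with $\partial F=\emptyset$. Applying \eqref{eq:gauge} to the seam gives
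\begin{equation}\label{eq:wall}
\Delta E_{L,M}=2X(a,b)\ .
\end{equation}

We can now state the result on which both main theorems rest. Fix a root $r\in V$, and put $\lambda(x)=X(r,x)$ and $\nabla_e\lambda=\lambda(e^+)-\lambda(e^-)$. The deterministic structure of this function was studied by Seb\H{o} \cite{Se90}.

\begin{theorem}\label{thm:coupling}
Let the $J_e$ be independent, with unimodal densities and finite means. On an extension of the probability space there is a random vector $W=(W_e)_{e\in E}$, with the same law as $J$, such that
\[ \EE[W_e\mid J]=\nabla_e\lambda\quad\text{for all } e\in E\ . \]
\end{theorem}

\begin{corollary}\label{cor:resistance}
Under the same assumptions, for every unit flow $g$ from a vertex $a$ to a vertex $b$ and every convex $\Psi$,
\[ \EE\,\Psi\big(X(a,b)\big)\le\EE\,\Psi\Big(\sum_e g_eJ_e\Big)\ . \]
In particular, if the variances are finite, $\Var X(a,b)$ is at most the effective resistance between $a$ and $b$ when each edge $e$ has resistance $\Var J_e$.
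\end{corollary}

\begin{proof}
Take $r=a$. Then $X(a,b)=\sum_e g_e\nabla_e\lambda=\EE[\sum_e g_eW_e\mid J]$, and Jensen's inequality applies. For the last statement, take $\Psi(x)=x^2$ and minimize over $g$.
\end{proof}

Theorem~\ref{thm:bound} follows from \eqref{eq:wall} by sending a flow $1/L$ up each of the $LM$ vertical dual edges.

\begin{remark}
The resistance bound is attained by two parallel edges with couplings uniform on $[-1,1]$. It applies to the spin glass on any planar graph. For example, in a box of $\ZZ^2$ with free boundary conditions, reversing the frustration of two plaquettes at distance $n\ge2$ changes the ground state energy by an amount of variance $O(\log n)$, uniformly in the box.
\end{remark}

\subsection{Outline of Proof}

The gradient $\nabla_e\lambda$ is a simple function of $J_e$ and of a critical value $c_e$. In Section~\ref{subsec:cycles} we attach a cycle to each edge, and show that two critical values can depend on each other's couplings only when their cycles coincide. This makes the Jacobian matrix of the critical values block triangular, with explicit blocks. We obtain $W$ by adding to $\nabla\lambda$ a correction with one random sign for each cycle. The independence of the $W_e$ then follows from Stokes' theorem.

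For Theorem~\ref{thm:vanish} we read the coupling in the opposite direction. The function $\lambda$ can be recovered from independent edge variables by a local exploration, described in Section~\ref{subsec:exploration}. The exploration has a clock, and $|X(A,B)|$ has the law of the time that it needs to get from $A$ to $B$. On $\ZZ^2$ there are two cases. If the clock runs forever, the exploration that computes the wall energy sees only a small fraction of the edges, and the resistance bound improves by this fraction. If the clock stops, we use planarity to show that it stops almost at once when the exploration starts from a large box. In either case the wall energy tends to zero.

\subsection{Critical Values and Critical Cycles}\label{subsec:cycles}

In this subsection we assume that no nontrivial integer combination of the $J_e$ vanishes. This holds almost surely, and it makes all minimizers unique.

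Let $e$ be an edge, with $x=e^-$ and $y=e^+$. Define $\cE_e(S)$ like $\cE(S)$, but using only sets $F$ that do not contain $e$. The {\it critical value\/} of $e$ is
\[ c_e=\cE_e(ry)-\cE_e(rx)\ . \]
It does not depend on $J_e$. If $e$ is a bridge, $c_e$ is identically $+\infty$ or $-\infty$. Otherwise it is a continuous, piecewise linear function of $J$. We have $\cE(rx)=\min\{\cE_e(rx),J_e+\cE_e(ry)\}$, and likewise with $x$ and $y$ exchanged. Therefore
\begin{equation}\label{eq:gradient}
\nabla_e\lambda=\sgn(c_eJ_e)\min\{|c_e|,|J_e|\}\ ,
\end{equation}
and, if $e$ is not a bridge,
\begin{equation}\label{eq:sum}
\cE(rx)+\cE(ry)+\max\{|c_e|,|J_e|\}=J_e+\cE_e(rx)+\cE_e(ry)\ .
\end{equation}

For a simple cycle $D$ with vertex set $V(D)$, let
\begin{equation}\label{eq:score}
s(D)=J(D)+2\min\big\{J(F):F\subset E\setminus D,\ \ \partial F\sd\{r\}\subset V(D)\big\}\ .
\end{equation}
Distinct cycles have distinct values of $s$, because $D$ is the set of edges with odd coefficient in $s(D)$. If $e$ is not a bridge, its {\it critical cycle\/} $D_e$ is the cycle through $e$ that minimizes $s$. Thus
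\begin{equation}\label{eq:order}
f\in D_e\quad\Longrightarrow\quad D_f=D_e\ \text{ or }\ s(D_f)<s(D_e)\ .
\end{equation}
Critical contours of a fixed ground state have a similar property; see \cite{ADNS10,NS26}.

For every cycle, fix an orientation and number its edges consecutively in that orientation. Let $i(e)$ be the number of $e$ in $D_e$. Let $\tau_e=1$ if the reference direction of $e$ agrees with the orientation of $D_e$, and $\tau_e=-1$ otherwise.

\begin{lemma}\label{lem:cycles}
There are signs $\chi_e=\pm1$ such that, for every edge $e$ that is not a bridge:
\begin{enumerate}
\item the right side of \eqref{eq:sum} equals $s(D_e)$;
\item $\partial c_e/\partial J_f=0$ if $f\notin D_e$;
\item $\partial c_e/\partial J_f=\tau_e\chi_e\chi_f\sgn\big(i(f)-i(e)\big)$ if $D_f=D_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_x$ and $F_y$ be the minimizers for $\cE_e(rx)$ and $\cE_e(ry)$. If $F_x\sd F_y$ contained a cycle $Z$, then $F_x\sd Z$ and $F_y\sd Z$ would be a different pair with the same boundaries and the same total weight. This contradicts uniqueness. So $F_x\sd F_y$ is a simple path from $x$ to $y$, which forms a cycle $D$ with $e$. The set $F=F_x\cap F_y$ is admissible in \eqref{eq:score}, and the right side of \eqref{eq:sum} is $J(D)+2J(F)$.

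Conversely, let $D'$ be any cycle through $e$, and let $F'$ be admissible for it. The set $\partial F'\sd rx$ is an even subset of the vertices of the path $D'\setminus\{e\}$. It is therefore the boundary of a subset $I$ of this path. Let $I'$ be the rest of the path. Then $F'\cup I$ and $F'\cup I'$ avoid $e$ and have boundaries $rx$ and $ry$. Their total weight is $J(D')+2J(F')-J_e$. It follows that $D=D_e$, that $F$ is the minimizer in \eqref{eq:score}, and that item 1 holds. Item 2 follows from
\begin{equation}\label{eq:derivative}
\partial c_e/\partial J_f=1_{\{f\in F_y\}}-1_{\{f\in F_x\}}\ .
\end{equation}

For item 3, let the $j$th edge $e_j$ of $D$ run from $x_{j-1}$ to $x_j$. The set $O=\partial F\sd\{r\}$ depends on $D$ but not on $e$. Put $\chi(j)=(-1)^{|O\cap\{x_0,\dots,x_{j-1}\}|}$ and $\chi_e=\chi(i(e))$. Reversing the reference direction of $e$ changes the signs of both $c_e$ and $\tau_e$, so we may assume that $e=e_i$ and $x=x_{i-1}$.

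Let $q_j=-1$ if $e_j\in F_x$, and $q_j=1$ otherwise. Then $q_i=1$, and \eqref{eq:derivative} equals $q_j$ for $f=e_j\ne e$. Since $\partial(F_x\cap D)=O\sd\{x_{i-1}\}$, the sequence $q$ changes sign exactly at the vertices of this set. Hence $q_j=\chi(i)\chi(j)$ for $j>i$, and $q_j=-\chi(i)\chi(j)$ for $j<i$.
\end{proof}

\subsection{An Exploration Process}\label{subsec:exploration}

Suppose that each directed edge $x\to y$ has a cost $k(x\to y)>0$. The following process is a form of the Chu-Liu-Edmonds algorithm for minimal arborescences \cite{CL65,Ed67}. With i.i.d.~exponential costs it is the loop contracting random walk of Ray and Sen \cite{RS24}.

\begin{definition}[Exploration from $A$]
The state is a list $(C_0,\dots,C_j)$ of disjoint sets, whose union is the set of {\it visited\/} vertices, together with a {\it depth\/} $d(x)\ge0$ for each visited vertex. Initially the list is $(A)$ and $d=0$.

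In each step, $d$ is raised at the same rate on all of $C_j$ until $d(x)=k(x\to y)$ for some edge with $x\in C_j$ and $y\notin C_j$. This is the {\it exit edge\/} of $C_j$. If $y$ has not been visited, $\{y\}$ is appended to the list, with $d(y)=0$. If $y\in C_i$, the entries $C_i,\dots,C_j$ are replaced by their union.
\end{definition}

We assume that there are no ties for the exit edge. This holds almost surely for the random costs used below. At all times,
\begin{equation}\label{eq:invariant}
d(x)\le k(x\to y)\quad\text{whenever } x\in C_i \text{ and } y\notin C_i\ .
\end{equation}
The {\it clock\/} is the common value of $d$ on $A$. It runs only while the list has a single entry. An {\it excursion\/} begins with an exit from $C_0$ and ends when the list next has a single entry. We write $T(A,B)$ for the value of the clock at the first visit to $B$, so that $T(A,B)=0$ if $A\cap B\ne\emptyset$. On a finite graph the exploration ends when $C_0=V$.

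Given $\mu:V\to\RR$, call $\mu(x)+k(x\to y)$ the {\it level\/} of the edge $x\to y$. We say that $\mu$ is {\it balanced\/} if, for every nonempty $S\subsetneq V$, the least level of an edge leaving $S$ equals the least level of an edge entering $S$. The next two lemmas are variants of known facts about max-balancing \cite{SS91} and about the order of steps in the algorithm \cite{RS24}. We include proofs.

\begin{lemma}\label{lem:balanced}
On a finite graph there is exactly one balanced function with $\mu(r)=0$. It is $\mu(x)=d(r)-d(x)$, where $d$ is the final depth in the exploration from $\{r\}$.
\end{lemma}

\begin{proof}
Let $\mu$ and $\mu'$ be balanced, and let $S$ be the set on which $\mu-\mu'$ attains its maximum $\kappa$. Suppose that $S\ne V$. In passing from $\mu'$ to $\mu$, the least level out of $S$ increases by $\kappa$, while the least level into $S$ increases by less. This is impossible, so $\mu-\mu'$ is constant.

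Now let $\mu=d(r)-d$. After a set $C$ has been formed by a merger, all depths in $C$ are raised by a common total amount $h(C)$. Given an edge $x\to y$, let $C$ be the first merged set that contains both of its ends. By \eqref{eq:invariant}, the level of the edge is at least $d(r)-h(C)$. Equality holds for the exit edges of the parts of $C$, and these edges join the parts in a directed cycle.

Given $S$, consider the merged sets that meet both $S$ and $V\setminus S$. Among those with the largest $h$, choose one, $C$, that is minimal under inclusion. Every edge across the cut has level at least $d(r)-h(C)$. Each part of $C$ lies on one side of the cut, so the directed cycle crosses the cut in both directions at exactly this level.
\end{proof}

We define {\it blocks\/} recursively. A single vertex, with depth $0$, is a block. The exit edge of a block is found by raising its depth as above. If $C_1,\dots,C_n$ are disjoint blocks and the exit edge of each ends in the next, cyclically, then their union is a block, with the raised depths. Blocks are finite and connected. In any exploration, all entries other than $C_0$ are blocks.

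\begin{lemma}\label{lem:blocks}
Suppose that an exploration starts from a single vertex of a block $C$, or that it starts from a set disjoint from $C$ and visits $C$ for the first time. Then it stays in $C$ until $C$ is the last entry of the list, with the depth of the block, and it next uses the exit edge of $C$.
\end{lemma}

\begin{proof}
This is clear for a single vertex. Let $C$ be formed from $C_1,\dots,C_n$, numbered so that the first vertex visited is in $C_1$. By induction the exploration builds $C_1$ and follows its exit edge into $C_2$, then builds $C_2$, and so on. The exit edge of $C_n$ returns to $C_1$, and the $n$ entries merge into $C$.
\end{proof}

\section{Proofs}

\subsection{Construction of the coupling}

We first take $J_e$ uniform on $[-w_e,w_e]$, with fixed $w_e>0$. Let $\bar c_e$ be the point of $[-w_e,w_e]$ closest to $c_e$, and put
\[ W_e^+=w_e-|J_e-\bar c_e|\ ,\qquad W_e^-=|J_e+\bar c_e|-w_e\ . \]
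Both lie in $[-w_e,w_e]$. By \eqref{eq:gradient},
\begin{equation}\label{eq:Wpm}
W_e^\pm=\nabla_e\lambda\pm\delta_e\ ,\qquad\text{where }\ \delta_e=w_e-\max\{|J_e|,|\bar c_e|\}\ .
\end{equation}
Note that $\delta_e=0$ when $|c_e|\ge w_e$, and in particular for bridges. Give each cycle $D$ a fair sign $\eta_D$, independently of each other and of $J$. Define
\begin{equation}\label{eq:W}
W_e=\nabla_e\lambda+\eta_{D_e}\tau_e\delta_e\ ,
\end{equation}
omitting the last term for bridges.

\begin{proposition}\label{prop:uniform}
The $W_e$ are independent, and $W_e$ is uniform on $[-w_e,w_e]$.
\end{proposition}

\begin{proof}
Choose smooth functions $\phi_e$, and let $I_e=\int_{-w_e}^{w_e}\phi_e$. On the box ${\cal B}=\prod_e[-w_e,w_e]$, define a map $\Phi$ by
\[ \Phi_e(J)=\frac12\int_0^{J_e-\bar c_e}\phi_e(w_e-|u|)\,du+\frac12\int_0^{J_e+\bar c_e}\phi_e(|u|-w_e)\,du\ . \]
This map is continuous, and it is smooth on each piece of a finite polyhedral decomposition of ${\cal B}$. We compute the integral of its Jacobian determinant in two ways.

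First, put
\[ \alpha_e=\tfrac12\big(\phi_e(W_e^+)+\phi_e(W_e^-)\big)\ ,\qquad \beta_e=\tfrac12\big(\phi_e(W_e^+)-\phi_e(W_e^-)\big)\ . \]
Almost everywhere, $\partial\Phi_e/\partial J_e=\alpha_e$, and $\partial\Phi_e/\partial J_f=-\beta_e\,\partial c_e/\partial J_f$ for $f\ne e$. The truncation of $c_e$ does not affect this formula, because $\beta_e=0$ when $|c_e|\ge w_e$. The row and the column of a bridge contain only the diagonal entry $\phi_e(W_e)$.

Group the remaining edges into classes according to their critical cycles, and order the classes by $s$. By \eqref{eq:order} and Lemma~\ref{lem:cycles}, the Jacobian matrix is block triangular. After conjugation by the signs $\chi_e$, the diagonal block of a class has entries
\[ \alpha_e1_{\{e=f\}}-\tau_e\beta_e\sgn\big(i(f)-i(e)\big)\ . \]
The principal minors of the matrix $(\sgn(j-i))_{i,j}$ equal $1$ in even size and $0$ in odd size. The determinant of the block is therefore
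\[ \frac12\prod_e(\alpha_e+\tau_e\beta_e)+\frac12\prod_e(\alpha_e-\tau_e\beta_e)\ , \]
with products over the class. This is the average of $\prod_e\phi_e(W_e)$ over the sign $\eta_D$ of the class. Consequently
\begin{equation}\label{eq:jacobian}
\det D\Phi(J)=\EE\Big[\prod_{e\in E}\phi_e(W_e)\,\Big|\,J\Big]\ .
\end{equation}

Second, direct substitution shows that $\Phi_e=\pm I_e/2$ on the face $J_e=\pm w_e$, whatever the value of $\bar c_e$. The linear function $\Theta_e=I_eJ_e/(2w_e)$ has the same values on these two faces. Replace the coordinates $\Phi_e$ by $\Theta_e$, one at a time. By Stokes' theorem, each replacement changes the integral of the Jacobian determinant by a term of the form
\[ \pm\int_{\partial{\cal B}}(\Phi_e-\Theta_e)\bigwedge_{f\ne e}d\Xi_f\ ,\qquad \Xi_f\in\{\Phi_f,\Theta_f\}\ . \]
On the faces $J_e=\pm w_e$ the first factor vanishes. On the faces $J_f=\pm w_f$ with $f\ne e$, the function $\Xi_f$ is constant. So every such term is zero, and $\int_{\cal B}\det D\Phi=\prod_eI_e$. Together with \eqref{eq:jacobian}, this gives $\EE\prod_e\phi_e(W_e)=\prod_eI_e/(2w_e)$.
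\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
A unimodal density is a mixture of uniform densities on centered intervals (Khinchin's representation). So there are independent variables $w_e>0$ given which the $J_e$ are independent and uniform on $[-w_e,w_e]$. Define $W$ by \eqref{eq:W}. By Proposition~\ref{prop:uniform}, $(w,W)$ has the law of $(w,J)$. Averaging over the signs $\eta_D$ gives $\EE[W_e\mid J]=\nabla_e\lambda$.
\end{proof}

The coupling also provides costs for the exploration:
\begin{equation}\label{eq:costs}
k(e^-\to e^+)=\frac{w_e+W_e}{2}\ ,\qquad k(e^+\to e^-)=\frac{w_e-W_e}{2}\ .
\end{equation}
The pairs of costs of different edges are independent. For an edge $e$ with ends $x,y$, and $s,t\ge0$,
\begin{equation}\label{eq:costlaw}
\PP\big(k(x\to y)>s,\ k(y\to x)>t\big)=\EE\Big(1-\frac{s+t}{w_e}\Big)_+=\PP(|J_e|>s+t)\ .
\end{equation}

\begin{proposition}\label{prop:balanced}
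Almost surely, $\lambda$ is balanced for the costs \eqref{eq:costs}.
\end{proposition}

\begin{proof}
Put $\ell_e=\frac12\big(\lambda(e^-)+\lambda(e^+)+w_e-\delta_e\big)$. By \eqref{eq:W}, the two directions of $e$ have levels $\ell_e$ and $\ell_e+\delta_e$. Orient each cycle $D$ against its fixed orientation if $\eta_D=1$, and along it if $\eta_D=-1$. The direction in which $D_e$ then traverses $e$ has level $\ell_e$. By \eqref{eq:sum} and Lemma~\ref{lem:cycles},
\begin{equation}\label{eq:level}
\ell_e\le\tfrac12s(D_e)-\cE(\emptyset)\ ,\quad\text{with equality if }\delta_e>0\ .
\end{equation}

Given a cut, let $e$ be an edge of the cut with the least $\ell_e$. If $\delta_e=0$, both directions of $e$ attain the least level. If $\delta_e>0$, then \eqref{eq:order} and \eqref{eq:level} show that every edge $f$ of $D_e$ in the cut has $D_f=D_e$ and $\ell_f=\ell_e$. The oriented cycle $D_e$ crosses the cut in both directions, and each crossing has level $\ell_e$.
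\end{proof}

\subsection{Defect energies as hitting times}

From now on the couplings have even log-concave densities, and the costs have the law \eqref{eq:costlaw}. The function $t\mapsto\PP(|J_e|>t)$ is then log-concave on $[0,\infty)$, so
\begin{equation}\label{eq:submult}
\PP(|J_e|>s+t)\le\PP(|J_e|>s)\,\PP(|J_e|>t)\ .
\end{equation}

We will halt explorations by one of four rules: when the clock reaches $t$; at the first visit to a given set; at the end of the excursion containing that visit; or at the end of the $n$th excursion. Fix a rule and a set $U\supset A$, and run the exploration in the subgraph induced by $U$. Let $\Omega_U$ be the event that it halts having visited all of $U$, and let $d_U$ be its depth at that moment. Both depend only on the costs inside $U$. The true exploration agrees with this one until it uses an edge leaving $U$, and depths never decrease. So, up to a null set, the event that the true exploration halts with visited set $U$ is
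\begin{equation}\label{eq:halt}
\Omega_U\cap\big\{k(x\to y)>d_U(x)\text{ for all edges with }x\in U,\ y\notin U\big\}\ .
\end{equation}

Condition on this event and on the costs inside $U$. The other edges remain independent, and those that do not touch $U$ keep their law. For an edge $e$ from $x\in U$ to $y\notin U$, the pair
\[ \big(k(x\to y)-d_U(x),\ k(y\to x)\big) \]
again has a law of the form \eqref{eq:costlaw}. If $J_e$ has density $\nu_e$, the new coupling has density proportional to $\nu_e(d_U(x)+|\cdot|)$, which is even and log-concave. We call the graph with $U$ contracted, carrying these new costs, the {\it reduced network}. If the list has a single entry at the halt, the exploration continues as the exploration from $U$ in the reduced network.

We write $\preceq$ for stochastic order, and put $\rho(A,B)=\EE\,T(A,B)$.

\begin{proposition}\label{prop:hitting}
Let $A$ and $B$ be disjoint nonempty sets in a finite graph.
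\begin{enumerate}
\item $T(A,B)$ has the law of $|X(A,B)|$. Hence this law is symmetric in $A$ and $B$, and it decreases stochastically when either set is enlarged.
\item Suppose that the exploration from $A$ is halted with a single entry $U$, disjoint from $B$. Let $T'$ be the further clock time until $B$ is visited, and let $U^+$ consist of $U$ and its neighbors. Then the conditional law of $T'$ given the past satisfies
\[ T(U^+,B)\preceq T'\preceq T(U,B)\ , \]
where the two outer variables have their unconditioned laws for the fixed set $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Contract $A$ to the root $r$ and $B$ to a vertex $b$. This does not change $T=T(A,B)$. By Lemma~\ref{lem:balanced} and Proposition~\ref{prop:balanced}, $X=X(A,B)$ is the final value of $d(r)-d(b)$. This difference stays constant once $b$ has joined $C_0$, which happens at clock time $T$. So $X\le T$.

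Halt when the clock reaches $t$. On $\{T>t\}$, the variable $X-t$ is the value at $b$ of the balanced function of the reduced network. By Proposition~\ref{prop:balanced} applied to that network, its conditional law is that of a defect energy. It is thus positive with probability $1/2$. Hence $\PP(T>t)=2\PP(X>t)=\PP(|X|>t)$. Since $X$ is symmetric in $A$ and $B$, and $T$ is monotone in $B$, item 1 follows.

By item 1 in the reduced network, $T'$ has the law of the time that the exploration from $B$ needs to reach $U$. This exploration must first visit $U^+$, and until then it depends only on edges with the original law. This gives the lower bound. The only modified costs that it can use are those of edges into $U$. By \eqref{eq:submult} they are stochastically smaller than the original ones, and lowering them can only make the exploration reach $U$ sooner. This gives the upper bound.
\end{proof}

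We record two consequences. Halting at clock time $s$ shows that $T=T(A,B)$ satisfies
\begin{equation}\label{eq:tail}
\PP(T>s+t)\le\PP(T>s)\,\PP(T>t)\ ,\quad\text{and hence}\quad \EE\,T\le\frac{t}{\PP(T\le t)}\ .
\end{equation}
Halting at the end of the excursion that first visits a set $S$ shows that
\begin{equation}\label{eq:triangle}
\rho(A,B)\le\rho(A,S)+\max_U\rho(U,B)\ ,
\end{equation}
where $U$ ranges over the sets that contain $A$ and a path from $A$ to $S$.

\subsection{The case of an unbounded clock}

For the rest of the paper the couplings are i.i.d.~as in Theorem~\ref{thm:vanish}, with variance $v$. In $\ZZ^2$, let
\[ Q_n=\{x:\|x\|_\infty\le n\}\ ,\qquad O_n=\{x:\|x\|_\infty\ge n\}\ . \]
The exploration of $\ZZ^2$ from a finite set $A$ visits infinitely many vertices. Its total clock time is
\[ \zeta(A)=\lim_{n\to\infty}T(A,O_n)\in(0,\infty]\ . \]
The results for finite graphs apply to $T(A,O_n)$, since we may contract $O_n$.

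The next argument uses the idea of Schramm and Steif \cite{SS10} that a function which can be computed by revealing few of its inputs has little correlation with linear functions.

\begin{proposition}\label{prop:unbounded}
If $\zeta(\{0\})=\infty$ almost surely, then the conclusion of Theorem~\ref{thm:vanish} holds.
\end{proposition}

\begin{proof}
In the dual of the cylinder, explore from $r=a$ until the end of the excursion that first visits $b$. Let ${\cal U}$ be the visited set, and call an edge {\it revealed\/} if it touches ${\cal U}$. Let ${\cal G}$ be generated by ${\cal U}$ and the costs of the revealed edges. Then $X=X(a,b)$ is ${\cal G}$-measurable, and so is $W_e$ for every revealed edge, by \eqref{eq:costs}.

Let $g$ be the flow $1/L$ on the vertical edges. Split $Y=\sum_eg_eW_e$ into the sum $Y_1$ over the revealed edges and the sum $Y_2$ over the others. By \eqref{eq:halt}, the unrevealed $W_e$ are independent given ${\cal G}$, with mean $0$ and variance $v$. Therefore
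\[ \EE\,Y_1^2=\EE\,Y^2-\EE\,Y_2^2=v\sum_eg_e^2\,\PP(e\text{ is revealed})\ . \]
Since $\EE[Y\mid J]=X$, we also have $\EE X^2=\EE[XY]=\EE[XY_1]$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:reveal}
\EE X^2\le v\sum_eg_e^2\,\PP(e\text{ is revealed})\ .
\end{equation}

Fix $t$ and $n$, and let $L>2n+1$ and $M\le KL$. Let $x$ lie in a row $j$ with $n<j<M-n$. If $x\in{\cal U}$, then $T(a,b)>t$ or $T(a,x)\le t$. The first event has probability at most $vK/t^2$, by Proposition~\ref{prop:hitting} and Corollary~\ref{cor:resistance}. The second has probability $\PP(T(x,a)\le t)$. To reach $a$, the exploration from $x$ must first reach distance $n$, so this probability is at most $\PP(T(\{0\},O_n)\le t)$.

At most $2n+2$ layers of vertical edges touch the excluded rows. So \eqref{eq:reveal} yields
\[ \EE X^2\le\frac{v(2n+2)}{L}+2vK\Big(\frac{vK}{t^2}+\PP\big(T(\{0\},O_n)\le t\big)\Big)\ . \]
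Let $L\to\infty$, then $n\to\infty$, then $t\to\infty$.
\end{proof}

\subsection{The case of a bounded clock}

Now suppose that $\zeta(\{0\})<\infty$ with positive probability. The first inequality in \eqref{eq:tail} passes to the limit, so $\zeta(\{0\})$ has finite mean. By Proposition~\ref{prop:hitting}, $\zeta(A)$ decreases stochastically when $A$ is enlarged. In particular, the numbers
\[ \bar\zeta_n=\EE\,\zeta(Q_n)=\lim_{N\to\infty}\rho(Q_n,O_N) \]
are finite and nonincreasing.

\begin{proposition}\label{prop:bounded}
If $\PP(\zeta(\{0\})<\infty)>0$, then $\bar\zeta_n\to0$.
\end{proposition}

\begin{proof}
Suppose that $\bar\zeta=\lim_n\bar\zeta_n>0$. We will show that an outgoing and an incoming exploration can cross a large annulus without meeting, with probability close to one. We will then contradict this by planarity.

\medskip\noindent{\it Step 1: there is a last excursion.}
Let $q(t)=\inf_n\PP(\zeta(Q_n)>t)$. Then $\int_0^\infty q=\bar\zeta>0$, and $\PP(\zeta(A)>t)\ge q(t)$ for every finite $A$. By Proposition~\ref{prop:hitting}, whenever an exploration is halted with a single finite entry, its clock goes on for more than $t$ with conditional probability at least $q(t)$. Hence $q(s+t)\ge q(s)q(t)$, and
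\begin{equation}\label{eq:qpositive}
q(t)>0\quad\text{for all }t\ .
\end{equation}

Fix a finite set $A$. Let ${\cal A}_n$ be the event that the $n$th excursion from $A$ is completed, and let $t_n$ be the clock time at which this happens. Since $\zeta(A)<\infty$, the event ${\cal A}_n\cap\{\zeta(A)>t_n+1\}$ occurs for only finitely many $n$. Its probability therefore tends to $0$. This probability is at least $q(1)\PP({\cal A}_n)$, so almost surely only finitely many excursions are completed.

Applying this to single vertices and using Lemma~\ref{lem:blocks}, we see that each vertex lies in only finitely many blocks. During the last excursion, each position of the list therefore settles to a final value. We obtain a finite set $C_0\supset A$ and disjoint blocks $C_1,C_2,\dots$ outside $C_0$, such that the exit edge of each ends in the next. We call any such infinite sequence of blocks a {\it chain}.

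\medskip\noindent{\it Step 2: the chain does not stay in a sector.}
We claim that almost surely, for every $m$, the chain of $A$ contains a lattice path outside $Q_m$ from a coordinate axis to one of the diagonals $x_1=\pm x_2$.

If not, then with positive probability some tail of the chain misses both axes or misses both diagonals. The tail is connected, so it lies in an open right-angled sector. There is then a vector $u\in\{(1,0),(0,1),(1,1),(1,-1)\}$ such that every line parallel to $u$ meets the chain in a finite set. Let $x\to y$ be the exit edge of $C_0$. Since $x$ is not in the chain, the chain avoids $x+\ZZ Nu$ for large $N$.

It follows that, for some deterministic $x,y,u,N$ and $t$, the following event has positive probability: $k(x\to y)\le t$, and $y$ lies in the first block of a chain that avoids $x+\ZZ Nu$. By ergodicity, almost surely its translate by $jNu$ occurs for some $j\in\ZZ$.

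Let $A_n=\{x+iNu:|i|\le n\}$, and suppose that this translate occurs with $|j|\le n$. If $\zeta(A_n)>t$, then at some clock time greater than $t$ the list of the exploration from $A_n$ consists of one finite set. By \eqref{eq:invariant} this set contains $y+jNu$. By Lemma~\ref{lem:blocks} it then contains the whole infinite chain, which is absurd. Hence $\PP(\zeta(A_n)>t)\to0$. This contradicts \eqref{eq:qpositive} and proves the claim.

\medskip\noindent{\it Step 3: two explorations that avoid each other.}
Let $\epsilon=1/100$. Choose $n_0<n<m<N<N'$, in this order, so that:
\begin{itemize}
\item $\bar\zeta_{n_0}\le(1+\epsilon/4)\bar\zeta$ and $\rho(Q_{n_0},O_n)\ge\bar\zeta/2$;
\item with probability at least $1-\epsilon$, the final set $C_0$ of the exploration from $A=Q_n$ lies in $Q_{m-1}$;
\item with probability at least $1-\epsilon$, the set $\Gamma_1$ visited from $A$ up to and including the first visit to $O_N$ contains a path outside $Q_m$ from an axis to a diagonal;
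\item $\rho(Q_N,O_{N'})\ge(1-\epsilon/4)\bar\zeta$.
\end{itemize}
Using the same costs, explore inward from $B=O_{N'}$. Let $\Gamma_2$ be the set visited up to and including the first visit to $Q_m$. By the symmetry of $\rho$,
\[ \EE\big[T(B,Q_{n_0})-T(B,Q_N)\big]\le\epsilon\bar\zeta/2\ . \]

Suppose that the excursion from $B$ which first visits $Q_N$ does not visit $A$. At its end the visited set $U$ satisfies $U^+\subset O_n$. By Proposition~\ref{prop:hitting}, the remaining time to reach $Q_{n_0}$ has conditional mean at least $\bar\zeta/2$. So this event has probability at most $\epsilon$.

Thus, with probability at least $1-2\epsilon$, this excursion visits $A$ and also $C_0\subset Q_{m-1}$. On this event, suppose that $x\in\Gamma_1\cap\Gamma_2$. Then $x\in Q_N\setminus Q_{m-1}$, so $x$ lies in the chain of $A$. By Lemma~\ref{lem:blocks}, the exploration from $\{x\}$ stays in this chain forever and never visits $A$.

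On the other hand, the exploration from $B$ visits $x$ and then $A$ during a single excursion. When it reaches $A$, the vertex $x$ lies in an entry other than the first. This entry and the later ones are blocks whose exit edges lead successively to $A$. By Lemma~\ref{lem:blocks} again, the exploration from $\{x\}$ does visit $A$. This contradiction shows that
\begin{equation}\label{eq:disjoint}
\PP(\Gamma_1\cap\Gamma_2=\emptyset)\ge1-2\epsilon\ .
\end{equation}

\medskip\noindent{\it Step 4: the explorations must meet.}
For disjoint sets $S_1$ and $S_2$, we have
\[ \PP(\Gamma_1=S_1,\ \Gamma_2=S_2)\le\PP(\Gamma_1=S_1)\,\PP(\Gamma_2=S_2)\ . \]
To see this, write both events in the form \eqref{eq:halt}, and condition on the costs inside $S_1$ and inside $S_2$. The only edges constrained by both events join some $x\in S_1$ to some $y\in S_2$. By \eqref{eq:costlaw}, such an edge contributes the factor $\PP(|J_e|>d_{S_1}(x)+d_{S_2}(y))$. By \eqref{eq:submult}, this is at most the product of its two separate factors. Summing over $S_1$ and $S_2$, we find that \eqref{eq:disjoint} also holds when $\Gamma_1$ and $\Gamma_2$ are sampled independently.

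Suppose that $\Gamma_1$ contains a path in $Q_N\setminus Q_m$ from an axis to a diagonal. A minimal such path joins the two sides of an octant. Its images under the eight symmetries of the square form a circuit around $Q_m$. The set $\Gamma_2$ contains a path from $B$ to $Q_m$, so it meets one of the eight images of $\Gamma_1$. The law of $\Gamma_1$ is invariant under these symmetries. Hence independent samples meet with probability at least $(1-\epsilon)/8>2\epsilon$, a contradiction.
\end{proof}

It remains to pass from large boxes to the cylinder.

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
By Propositions~\ref{prop:unbounded} and \ref{prop:bounded}, we may assume that $\bar\zeta_n\to0$. We work in the graph $(\ZZ/L\ZZ)\times\{0,\dots,M\}$, with $M\le KL$. Let $P_j$ be the union of rows $0,\dots,j$, and let $B$ be row $M$. By \eqref{eq:wall} and Proposition~\ref{prop:hitting}, $|\Delta E_{L,M}|$ has the law of $2T$, where $T=T(P_0,B)$. By \eqref{eq:tail}, $\PP(T>2i\,\EE T)\le2^{-i}$ for all integers $i\ge1$. It therefore suffices to show that $\rho(P_0,B)\to0$, uniformly in $M$.

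Fix $\epsilon\in(0,1/4)$ and $n\ge1$. Put $h=\lfloor\epsilon L\rfloor$, and take $L$ so large that $h>n$. We claim that
\begin{equation}\label{eq:step}
\rho(P_j,B)\le\rho(P_{j+h},B)+16\bar\zeta_n+\sqrt{\frac{8v}{\log(h/n)}}\qquad\text{if } j+2h\le M\ .
\end{equation}
By \eqref{eq:triangle},
\[ \rho(B,P_j)\le\rho(B,P_{j+h})+\rho(U,P_j) \]
for some set $U$ that contains a path from $B$ to a vertex $z$ in row $j+h$. The square $z+Q_h$ fits in the cylinder, and its bottom side lies in $P_j$. By \eqref{eq:triangle} again,
\begin{equation}\label{eq:twoterms}
\rho(P_j,U)\le\rho(P_j,z+Q_n)+\rho(U',U)
\end{equation}
for some set $U'$ that contains a path from $P_j$ to $z+Q_n$.

For the first term of \eqref{eq:twoterms}, explore from $z+Q_n$. With probability at least $1/2$, the boundary of $z+Q_h$ is reached by time $2\bar\zeta_n$. By rotation invariance, with probability at least $1/8$ it is reached by that time and the first visit is on the bottom side. So \eqref{eq:tail} gives $\rho(z+Q_n,P_j)\le16\bar\zeta_n$.

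The second term vanishes if $U$ and $U'$ intersect. Otherwise, both sets meet the boundary of $z+Q_i$ for each $n\le i\le h$. These boundaries are disjoint cycles of length $8i$. The effective resistance between $U$ and $U'$ is therefore at most
\[ v\Big(\sum_{i=n}^h\frac1{8i}\Big)^{-1}\le\frac{8v}{\log(h/n)}\ . \]
By Corollary~\ref{cor:resistance} and Proposition~\ref{prop:hitting}, $\rho(U',U)$ is at most the square root of this quantity. This proves \eqref{eq:step}.

Apply \eqref{eq:step} with $j=0,h,2h,\dots$ until $M-j<2h$. This takes at most $M/h\le2K/\epsilon$ steps. For the final $j$, the resistance between $P_j$ and $B$ is $v(M-j)/L\le2v\epsilon$. Hence
\[ \limsup_{L\to\infty}\ \max_{M\le KL}\ \rho(P_0,B)\le\frac{32K\bar\zeta_n}{\epsilon}+\sqrt{2v\epsilon}\ . \]
Letting $n\to\infty$ and then $\epsilon\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AD14} L.-P. Arguin and M. Damron, On the number of ground states of the Edwards-Anderson spin glass model, {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 50} (2014), 28--62.

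\bibitem{ADNS10} L.-P. Arguin, M. Damron, C.M. Newman and D.L. Stein, Uniqueness of ground states for short-range spin glasses in the half-plane, {\it Commun. Math. Phys.} {\bf 300} (2010), 641--657.

\bibitem{ANSW14} L.-P. Arguin, C.M. Newman, D.L. Stein and J. Wehr, Fluctuation bounds for interface free energies in spin glasses, {\it J. Stat. Phys.} {\bf 156} (2014), 221--238.

\bibitem{Ba82} F. Barahona, On the computational complexity of Ising spin glass models, {\it J. Phys. A} {\bf 15} (1982), 3241--3253.

\bibitem{BMRU80} I. Bieche, R. Maynard, R. Rammal and J.P. Uhry, On the ground states of the frustration model of a spin glass by a matching method of graph theory, {\it J. Phys. A} {\bf 13} (1980), 2553--2576.

\bibitem{Bo05} S. Boettcher, Stiffness of the Edwards-Anderson model in all dimensions, {\it Phys. Rev. Lett.} {\bf 95} (2005), 197205.

\bibitem{BM84} A.J. Bray and M.A. Moore, Lower critical dimension of Ising spin glasses: a numerical study, {\it J. Phys. C} {\bf 17} (1984), L463--L468.

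\bibitem{CL65} Y.J. Chu and T.H. Liu, On the shortest arborescence of a directed graph, {\it Sci. Sinica} {\bf 14} (1965), 1396--1400.

\bibitem{CWZ26} M. Chueng, H. Wang and K. Zhu, Boundary free energies, quenched mixing, and Gibbs-state selection in disordered Ising models, arXiv:2608.24261.

\bibitem{CE84} P. Collet and J.-P. Eckmann, A spin glass model with random couplings, {\it Commun. Math. Phys.} {\bf 93} (1984), 379--406.

\bibitem{Ed67} J. Edmonds, Optimum branchings, {\it J. Res. Nat. Bur. Standards} {\bf 71B} (1967), 233--240.

\bibitem{EA75} S.F. Edwards and P.W. Anderson, Theory of spin glasses, {\it J. Phys. F} {\bf 5} (1975), 965--974.

\bibitem{FH88} D.S. Fisher and D.A. Huse, Equilibrium behavior of the spin-glass ordered phase, {\it Phys. Rev. B} {\bf 38} (1988), 386--411.

\bibitem{KW18} H. Khoshbakht and M. Weigel, Domain-wall excitations in the two-dimensional Ising spin glass, {\it Phys. Rev. B} {\bf 97} (2018), 064410.

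\bibitem{McM84} W.L. McMillan, Domain-wall renormalization-group study of the two-dimensional random Ising model, {\it Phys. Rev. B} {\bf 29} (1984), 4026--4029.

\bibitem{NS01} C.M. Newman and D.L. Stein, Are there incongruent ground states in 2D Edwards-Anderson spin glasses?, {\it Commun. Math. Phys.} {\bf 224} (2001), 205--218.

\bibitem{NS26} C.M. Newman and D.L. Stein, Absence of $\sigma$-criticality in short-range spin glasses, arXiv:2611.31584.

\bibitem{Pei26} Y.R. Pei, Positive-temperature spin-glass order on the three-dimensional Migdal-Kadanoff lattice, arXiv:2609.38220.

\bibitem{RS24} G. Ray and A. Sen, Minimal spanning arborescence, arXiv:2401.13238.

\bibitem{Re17} N. Read, Triviality of the ground-state metastate in long-range Ising spin glasses in one dimension, arXiv:1709.05270.

\bibitem{SS91} H. Schneider and M.H. Schneider, Max-balancing weighted directed graphs and matrix scaling, {\it Math. Oper. Res.} {\bf 16} (1991), 208--222.

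\bibitem{SS10} O. Schramm and J.E. Steif, Quantitative noise sensitivity and exceptional times for percolation, {\it Ann. of Math.} {\bf 171} (2010), 619--672.

\bibitem{Se90} A. Seb\H{o}, Undirected distances and the postman-structure of graphs, {\it J. Combin. Theory Ser. B} {\bf 49} (1990), 10--39.

\bibitem{St14} D.L. Stein, Frustration and fluctuations in systems with quenched disorder, arXiv:1406.0816.

\end{thebibliography}

\end{document}
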